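\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\E}{\mathbb E}
\newcommand{\rmd}{\mathrm d}\newcommand{\rme}{\mathrm e}\newcommand{\rmi}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\J}{\mathcal J}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A continuum of quantum limits in pseudo-integrable billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the velocities of the energy levels of a barrier billiard, or of a
translation surface, under stretching have an absolutely continuous limiting
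distribution. As an application we find that, for almost every such billiard or
surface, no subsequence of eigenfunctions of positive lower density converges in
phase space. In particular quantum ergodicity fails, with a lower bound for the
quantum variance that depends only on the number of singular points.
\end{abstract}

\section{Introduction}

How many limiting distributions are needed to account for the bulk of the
eigenfunctions of a billiard? If the classical flow is ergodic, one is enough
\cite{ZZ}. A generic rectangle needs a continuum, one for each invariant torus.
Between these lie the pseudo-integrable billiards of Richens and Berry \cite{RB}.
Their classical motion conserves a set of directions, but waves are diffracted into
all directions at the vertices. \v{S}eba's point scatterer is a solvable model of
this situation, and for it Keating, Marklof and Winn \cite{KMW} found eigenfunctions
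that stay attached to the tori of the unperturbed problem, under a hypothesis on the
spectrum. Here we treat pseudo-integrable billiards themselves, and make no
hypothesis on the spectrum.

Let $M$ be one of the following.
\begin{itemize}
\item A \emph{barrier billiard}: a rectangle with finitely many disjoint horizontal
or vertical segments removed, each meeting the boundary in at most one endpoint. We
impose Dirichlet conditions. The \emph{singular points} are the interior endpoints
of the segments, which we call tips.
\item A compact \emph{translation surface} of genus $g\geq2$ whose cone angles all
equal $4\pi$. Almost every translation surface is of this kind. The singular points
are the $2g-2$ cone points.
\end{itemize}
We normalise the area to be $1$ and write $r$ for the number of singular points.
Let $\Phi_j$ be an orthonormal basis of eigenfunctions of $-\Delta$, with
eigenvalues $E_j$ and counting function $N(\Lambda)\sim\Lambda/4\pi$. For $E_j>0$ we
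define
\begin{equation}
\kappa_j=\frac1{E_j}\int_M\big(|\partial_x\Phi_j|^2-|\partial_y\Phi_j|^2\big),
\qquad
\nu_\Lambda=\frac1{N(\Lambda)}\sum_{E_j\leq\Lambda}\delta_{\kappa_j},
\end{equation}
and we put $\kappa_j=0$ for a constant eigenfunction. The number $\kappa_j$ is the
expectation of $\cos2\theta$, where $\theta$ is the direction of the momentum. It is
also the velocity of $\log E_j$ when $M$ is stretched. Quantum ergodicity would
force $\nu_\Lambda\to\delta_0$.

We consider families $M_\omega$, $\omega\in\Omega$, whose parameters include the
stretch and the positions of the singular points. These \emph{standard families} are
defined in section \ref{sec:two}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M_\omega$ be a standard family. Every sequence $\Lambda_n\to\infty$ has a
subsequence for which there are probability measures $\nu^\omega$ on $[-1,1]$ with
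\begin{equation}\label{eq:young}
\int_Q\nu^\omega_{\Lambda_n}\,\rmd\omega\longrightarrow\int_Q\nu^\omega\,\rmd\omega
\qquad\text{weakly, for every box }Q\subset\Omega.
\end{equation}
For any such limit and almost every $\omega$, the measure $\nu^\omega$ is absolutely
continuous. Its variance is at least a constant $c_r>0$ depending only on $r$.
\end{theorem}

For individual billiards this has the following consequence. Almost every refers to
Lebesgue measure on the side lengths and the coordinates of the barriers, or in
period coordinates.

\begin{corollary}\label{cor:main}
For almost every barrier billiard, almost every translation surface of genus
$g\geq2$, and every orthonormal basis of eigenfunctions, the following hold.
\begin{enumerate}
\item[(i)] Along any set of indices of positive lower density, the limit points of
$\kappa_j$ form a set of positive Lebesgue measure.
\item[(ii)] Any subsequence of eigenfunctions of positive lower density has a
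continuum of distinct quantum limits, each projecting to area measure on $M$. In
particular it does not converge in phase space.
\item[(iii)] $\limsup_{\Lambda\to\infty}N(\Lambda)^{-1}\sum_{E_j\leq\Lambda}\kappa_j^2\geq c_r$.
\end{enumerate}
\end{corollary}

The closest earlier result is that of Marklof and Rudnick \cite{MR}: in a rational
polygon or translation surface, a subsequence of density one equidistributes in
position. They left the behaviour in momentum open. Corollary \ref{cor:main} shows
that their theorem has no counterpart in phase space, either for Liouville measure or
for any other measure. This does not follow from the lack of ergodicity. For
example, a magnetic Laplacian on the torus can be quantum uniquely ergodic although
the geodesic flow is integrable \cite{MoR}.

For the \v{S}eba billiard, Kurlberg and Uebersch\"ar \cite{KU} extended the
localisation of \cite{KMW} to a full-density subsequence of the new eigenfunctions
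on Diophantine tori. Both papers use the explicit eigenfunctions of a rank-one
perturbation, whereas a barrier is a perturbation of infinite rank. For polygons,
Bogomolny and Schmit \cite{BS} predicted strong structure in momentum space, and
Friedland and Uebersch\"ar \cite{FU} constructed quasimodes of width
$E^{3/8+\epsilon}$ localised in momentum. Varying a parameter in order to control
true eigenfunctions is the idea of Hassell \cite{Ha}, developed further in
\cite{Go,GH,LZ}. Those arguments start from quasimodes whose width is at most of the
order of the mean spacing. No positive-density family of such quasimodes, localised
in momentum, is known in our setting.

We use instead the fact that the commutator of $\Delta$ with
$\partial_x^2-\partial_y^2$ has finite rank. Stretching therefore moves the levels
as a gas of the kind introduced by Pechukas \cite{Pe} and Yukawa \cite{Yu}, in which
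each level carries a finite-dimensional spin, made of its coefficients at the
singular points. Related Cauchy matrices appear in Bogomolny's model of the barrier
billiard \cite{Bo}. A singular part of $\nu^\omega$ would come from levels that move
with constant velocity on the scale of the mean spacing. By moving the singular
points we show that half of the spin of such a level is constant. The commutator
identity then gives a monotone quantity, and stationarity forces the eigenfunction
to have a sharp value of $\cos2\theta$. The local Weyl law bounds the number of such
eigenfunctions.

The argument needs each singular point to be movable on its own, so it does not
cover L-shaped tables or triangles. It does not identify $\nu^\omega$, nor decide
whether a typical quantum limit is carried by finitely many directions.

\section{Realisation of the operators}\label{sec:two}

\subsection{Standard families}

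We use the forms
\[
H(u,v)=\int_M(u_xv_x+u_yv_y),\qquad B(u,v)=\int_M(u_xv_x-u_yv_y)
\]
on $H^1_0(M)$ for a billiard and on $H^1(M)$ for a surface, and write $H$ also for
the operator $-\Delta$ defined by the first. Let $M^\circ$ be $M$ without its
boundary and singular points.

A tip can be moved along its barrier. A neighbourhood of a cone point is a double
cover of a disc, branched over the centre, and we move the cone point by replacing
this with the cover branched over a nearby point. A \emph{standard family} has
parameters $\omega=(t,\delta,\delta')$, with $|t|<1$ and $(\delta,\delta')$ in an
open subset of $\R^d\times\R^{d'}$, such that:
\begin{itemize}
\item $M_{(t,\delta,\delta')}$ is the image of $M_{(0,\delta,\delta')}$ under
$(x,y)\mapsto(\rme^{-t/2}x,\rme^{t/2}y)$;
\item at $t=0$, each coordinate $\delta_l$ moves one singular point at unit speed.
There is one coordinate for each tip, and a horizontal and a vertical one for each
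cone point;
\item $\delta'$ stands for any further parameters, on which the positions of the
barriers, or the periods, depend continuously.
\end{itemize}
Boxes are compact, with non-empty interior and sides parallel to the axes.

Stretching identifies the $L^2$ spaces for different $t$, and then
\begin{equation}\label{eq:stretch}
H_{t+s}=H_t\cosh s+B_t\sinh s,\qquad B_{t+s}=B_t\cosh s+H_t\sinh s .
\end{equation}
By analytic perturbation theory \cite[chapter VII]{Ka}, for all but countably many
$t$ any two eigenvalue branches that meet at $t$ are identical. For such $t$ the
form $B$ is scalar on every eigenspace, so $\kappa_j=\partial_t\log E_j$ does not
depend on the basis. We may therefore work with a real basis, chosen measurably in
$\omega$.

Throughout, $\Lambda$ is a large energy. Unless stated otherwise, the constants
implied by $O(\cdot)$ and $\ll$ depend only on $r$. The estimates hold once
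$\Lambda$ exceeds a threshold, which may depend on a compact set of parameters.

\subsection{Eigenfunctions near the singular points}

Near a singular point $p$ we use the coordinate
$z=\sqrt\Lambda\,(x+\rmi y-p)$, with $\arg z$ taken modulo $4\pi$. Near a tip we
extend functions to this double cover by odd reflection in the barrier. Put $c_0=1$
for surfaces and $c_0=\frac12$ for billiards, and define
\[
\ell(u)^2=\Lambda\sum_p\int_{M\cap\{|z|<1\}}u^2\,\rmd x\,\rmd y,
\qquad \ell_j=\ell(\Phi_j).
\]
Let $u$ be a real eigenfunction with eigenvalue at most $5\Lambda$. Expanding in the
Bessel functions $J_{n/2}$ gives $u=u_{\rm ev}+u_{\rm odd}$ for $|z|\leq\frac12$.
Here $u_{\rm ev}$ is a smooth solution on the disc, bounded with its derivatives by
$O(\ell(u))$, and
\begin{equation}\label{eq:expansion}
u_{\rm odd}=\Re\big(a_p(u)z^{1/2}+\beta_p(u)z^{3/2}\big)+O\big(\ell(u)|z|^{5/2}\big).
\end{equation}
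The expansion may be differentiated, and $|a_p(u)|+|\beta_p(u)|\ll\ell(u)$. The
branch of $z^{1/2}$ is chosen continuously in $\omega$. At a tip whose barrier has
direction $\zeta\in\{\pm1,\pm\rmi\}$, the number $\zeta a_p(u)^2$ is real. We set
\[
a(u)=(a_p(u))_p,\qquad b(u)=\big(3\pi c_0\,\overline{\beta_p(u)}\big)_p ,
\]
and use a dot for the real inner product on $\C^r=\R^{2r}$.

\begin{lemma}\label{lem:weyl}
We have $\sum_{E_j\leq5\Lambda}(1+\ell_j^2)\ll\Lambda$.
\end{lemma}
\begin{proof}
For $f=\sum_{E_j\leq5\Lambda}f_j\Phi_j$, the function
$U=\sum f_j\Phi_j\cosh(s\sqrt{E_j})$ is harmonic on $M^\circ\times\R$. Extend $U^2$
by zero across a Dirichlet boundary, or sum it over the two sheets near a cone
point. The result is continuous and subharmonic on Euclidean balls of radius
$\Lambda^{-1/2}$. The mean value inequality gives $\sup f^2\ll\Lambda\|f\|^2$, so
$\sum_{E_j\leq5\Lambda}\Phi_j^2\ll\Lambda$ everywhere. Integrate this over $M$ and
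over the sets $|z|<1$.
\end{proof}

The next two lemmas are applications of Green's formula. Identities of the first
kind go back to Grisvard \cite{Gr}. The second is a finite-difference form of the
variational formula for a crack tip or a branch point; compare \cite{Gr,KK}.

\begin{lemma}\label{lem:comm}
If $u,v$ are real eigenfunctions with eigenvalues $E,E'\leq5\Lambda$, then
\[
(E-E')\,\Lambda^{-1}B(u,v)=b(u)\cdot a(v)-a(u)\cdot b(v).
\]
\end{lemma}
\begin{proof}
Let $f=\Lambda^{-1}(u_{yy}-u_{xx})$. It solves $-\Delta f=Ef$ in $M^\circ$. By odd
reflection it is smooth up to the sides and the right-angled corners, and vanishes
there. Near $p$ we have $f=-2(\partial_z^2+\partial_{\bar z}^2)u$, so
\[
f_{\rm odd}=\Re\big(\tfrac12a_p(u)z^{-3/2}-\tfrac32\beta_p(u)z^{-1/2}\big)+O(|z|^{1/2}).
\]
Let $M_\epsilon$ be $M$ without the sets $|z|<\epsilon$, and write
$z=\rho\rme^{\rmi\varphi}$. Then $\int_{M_\epsilon}fv\to\Lambda^{-1}B(u,v)$ as
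$\epsilon\to0$, while
\[
(E-E')\int_{M_\epsilon}fv
=c_0\sum_p\int_0^{4\pi}(v\,\partial_\rho f-f\,\partial_\rho v)\,\rho\,\rmd\varphi
\,\Big|_{\rho=\epsilon}.
\]
A pair of terms $\Re(Pz^{-s})$ in $f$ and $\Re(P'z^{s})$ in $v$ contributes
$-4\pi s\Re(PP')$ to the angular integral. All other pairs are orthogonal or
contribute $o(1)$. Taking $s=\frac12$ and $s=\frac32$ gives the limit
$3\pi c_0\sum_p\Re\big(\beta_p(u)a_p(v)-a_p(u)\beta_p(v)\big)$.
\end{proof}

Suppose that $M'$ is obtained from $M$ by moving $p$ along a short segment. Away
from the segment the two spaces are canonically the same, so we identify $L^2(M)$
with $L^2(M')$.

\begin{lemma}\label{lem:move}
Let $p$ be moved by $h/\sqrt\Lambda$, where $h\in\C$ and $|h|\leq\frac1{10}$. If
$u,v$ are real eigenfunctions on $M,M'$ with eigenvalues $E,E'\leq5\Lambda$, then
\begin{equation}\label{eq:move}
(E'-E)\langle u,v\rangle=\pi c_0\Re\big(h\,a_p(u)a_p(v)\big)+O\big(|h|^2\ell(u)\ell(v)\big).
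\end{equation}
If $E\leq3\Lambda$, the projection of $u$ onto the eigenfunctions of $M'$ with
eigenvalue above $4\Lambda$ has norm $O(\Lambda^{-1/2}\ell(u))$.
\end{lemma}
\begin{proof}
The region $|z|<2|h|$ contributes $O(|h|^2\ell(u)\ell(v))$ to the left-hand side of
\eqref{eq:move}. The rest equals
$c_0\int_0^{4\pi}(u\,\partial_\rho v-v\,\partial_\rho u)\rho\,\rmd\varphi$ at
$\rho=2|h|$. Products of an even and an odd part integrate to zero. The even parts
contribute $O(|h|^2\ell(u)\ell(v))$, by Green's formula in the disc. Up to the same
error, the odd parts can be replaced by $\Re f_1$ and $\Re f_2$, where
$f_1=a_p(u)z^{1/2}$ and $f_2=a_p(v)(z-h)^{1/2}$. By the Cauchy--Riemann equations
the integral is then $\Im\oint f_1\,\rmd f_2$, taken twice around the circle. Since
\[
f_1\,\rmd f_2=a_p(u)a_p(v)\Big(\frac12+\frac h{4z}+\cdots\Big)\rmd z,
\]
this equals $\pi\Re(h\,a_p(u)a_p(v))$.

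For the last assertion take a radial cut-off $\chi$ that vanishes for
$|z|\leq\frac14$ and equals $1$ for $|z|\geq\frac12$. Then $\chi u$ is in the domain
of the Laplacian $H'$ of $M'$, with $\|u-\chi u\|\ll\Lambda^{-1/2}\ell(u)$ and
$\|(H'-E)\chi u\|\ll\Lambda^{1/2}\ell(u)$.
\end{proof}

\section{Level dynamics}

\subsection{Counting estimates}

Let $A$ be the matrix with entries $A_{jk}=\Lambda^{-1}B(\Phi_j,\Phi_k)$, for
$E_j,E_k\leq4\Lambda$. Then $\|A\|\leq4$ and $A_{jj}=\kappa_jE_j/\Lambda$. Put
\[
\J=\{j:\Lambda<E_j\leq2\Lambda\},\qquad V_j=\sum_{k\neq j}A_{jk}^2 .
\]
We write $F_\epsilon$ for the open $\epsilon$-neighbourhood of a set $F\subset\R$.

\begin{lemma}\label{lem:sharp}
For fixed $M$, $F\subset[-1,1]$ and $\epsilon>0$,
\[
\limsup_{\Lambda\to\infty}\Lambda^{-1}
\#\{j\in\J:\kappa_j\in F_\epsilon,\ V_j\leq\epsilon^2/100\}\ll|F_{2\epsilon}|^{1/2}.
\]
\end{lemma}
\begin{proof}
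We use semiclassical operators with $\hbar=\Lambda^{-1/2}$ and kernels compactly
supported in $M^\circ\times M^\circ$. The set of $\theta$ with
$\cos2\theta\in F_{2\epsilon}$ has measure $O(|F_{2\epsilon}|^{1/2})$. So we can
choose $\chi\in C_c^\infty(T^*M^\circ)$ with $0\leq\chi\leq1$, supported where
$\frac12<|\xi|^2<3$ and $\cos2\theta\notin F_{2\epsilon}$, such that
$\int_{1\leq|\xi|^2\leq2}(1-\chi)\ll|F_{2\epsilon}|^{1/2}$. The interior local Weyl
law (see \cite[lemma 4]{ZZ} and \cite{MR}) states that
\begin{equation}\label{eq:lwl}
\Lambda^{-1}\sum_{j\in\J}\big(1-\langle\Op(\chi)\Phi_j,\Phi_j\rangle\big)
\longrightarrow(2\pi)^{-2}\int_{1\leq|\xi|^2\leq2}(1-\chi).
\end{equation}
Each term has real part at least $-o(1)$.

If $\kappa_j\in F_\epsilon$, let
$f=\Op\big(\chi|\xi|^{-2}(\cos2\theta-\kappa_j)^{-1}\big)\Phi_j$. These symbols form
a bounded family. Uniformly in $j$, we have $\|f\|\leq2/\epsilon+o(1)$ and
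$\|(H-E_j)f\|=O_\chi(\Lambda^{1/2})$. Hence the part of $f$ above the energy
$4\Lambda$ is bounded in $H^1$, and the symbolic calculus gives
\[
\langle\Op(\chi)\Phi_j,\Phi_j\rangle
=\Lambda^{-1}(B-\kappa_jH)(f,\Phi_j)+o(1)
=\sum_{k\neq j}A_{jk}\langle f,\Phi_k\rangle+o(1).
\]
When $V_j\leq\epsilon^2/100$ this has modulus at most $\frac15+o(1)$. Compare with
\eqref{eq:lwl}.
\end{proof}

\begin{lemma}\label{lem:tail}
For $1\leq L\leq\Lambda$ we have
$\sum_{j\in\J}\sum_{|E_k-E_j|>L}A_{jk}^2\ll\Lambda/L$.
\end{lemma}
\begin{proof}
Let $R_s$ be the diagonal matrix with entries $(E_j-s-\rmi L)^{-1}$. By lemma
\ref{lem:comm}, the commutator $[A,R_s]$ has rank at most $4r$. Its norm is at most
$8/L$, so
\[
\sum_{j,k}\frac{(E_j-E_k)^2A_{jk}^2}{|E_j-s-\rmi L|^2\,|E_k-s-\rmi L|^2}\ll L^{-2}.
\]
Integrate over $0\leq s\leq3\Lambda$. If $j\in\J$ and $|E_k-E_j|>L$, the range
$|s-E_j|\leq L$ contributes at least $A_{jk}^2/5L$.
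\end{proof}

We also have to exclude large clusters of levels. For this we use the convexity of
spectral sums, in the manner of Serre's compensated integrability \cite{Se}. Let
$(\omega,E)$ be uniformly distributed in $Q\times[\Lambda,2\Lambda]$, where $Q$ is a
box, and put
\[
\lambda_j=E_j-E,\qquad n_0=\#\{j:|\lambda_j|\leq1\},\qquad
D=\sum_{|\lambda_j|\leq1}\sum_{k\neq j}\frac{A_{jk}^2}{1+|\lambda_k|}.
\]

\begin{lemma}\label{lem:cluster}
We have $\limsup_{\Lambda\to\infty}\E(n_0D)\ll1$, with a constant independent of $Q$.
\end{lemma}
\begin{proof}
Fix $\delta,\delta'$, and let $X,Y$ be the forms $\int u_xv_x$, $\int u_yv_y$ at
$t=0$. Take a smooth convex function $G$ that vanishes on $[3,\infty)$, with $G''$
supported in $[-3,3]$ and $G''\geq1$ on $[-2,2]$. For $s_1,s_2>0$ let
\[
S(s_1,s_2)=\Tr G(s_1X+s_2Y-\Lambda).
\]
Since $G$ is non-negative and non-increasing, the min-max principle shows that $S$
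is the supremum of the same expression over finite-dimensional compressions. Hence
$S$ is convex. By Weyl's law, $\Lambda^{-2}S$ converges to a fixed multiple of
$(s_1s_2)^{-1/2}$.

Let $\mathcal R$ be the compact set of points $s=(\Lambda/E)(\rme^t,\rme^{-t})$,
with $t$ in the corresponding side of $Q$ and $\Lambda\leq E\leq2\Lambda$. A convex
function is twice differentiable almost everywhere, and the determinant of its
Hessian is the density of the absolutely continuous part of its Monge--Amp\`ere
measure. These measures converge weakly when the functions converge \cite{Gu}.
Therefore
\begin{equation}\label{eq:MA}
\limsup_{\Lambda\to\infty}\ \Lambda^{-4}\int_{\mathcal R}\det\nabla^2S\ll|\mathcal R| .
\end{equation}
By lemma \ref{lem:weyl}, $\Lambda^{-2}S$ is bounded near $\mathcal R$, and hence so
is its gradient on $\mathcal R$. The expression under the $\limsup$ is thus bounded
uniformly in $\delta,\delta'$.

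At the point $s$ the operator is $(\Lambda/E)(H_t-E)$. Its compression to the span
of the $\Phi_j$ with $E_j\leq4\Lambda$ gives a smooth function touching $S$ from
below. By the Daleckii--Krein formula \cite{Bh}, the second derivative of this
function in the direction of a matrix $P$ is
\[
\mathcal Q(P)=\sum_{j,k}g_{jk}P_{jk}^2,
\]
where $g_{jk}\geq0$ is the divided difference of $G'$ at $\Lambda\lambda_j/E$ and
$\Lambda\lambda_k/E$. If $|\lambda_j|\leq1$ then $g_{jk}\geq(1+|\lambda_k|)^{-1}$.
The directions $(s_1,s_2)$ and $(s_1,-s_2)$ correspond to the matrices
$P_1=(\Lambda/E)\operatorname{diag}(E_j)$ and $P_2=(\Lambda^2/E)A$. As $P_1$ is
diagonal,
\[
\det\nabla^2S\gg\mathcal Q(P_1)\min_{c\in\R}\mathcal Q(P_2-cP_1)
\gg\Lambda^2n_0\cdot\Lambda^2D
\]
almost everywhere. The map $(t,E/\Lambda)\mapsto s$ has Jacobian comparable to $1$.
Insert this in \eqref{eq:MA} and average over $\delta,\delta'$.
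\end{proof}

\subsection{The local limit}\label{sec:limit}

Take a sequence of standard families of the same kind and with the same $r$, boxes
$Q_n$, and energies $\Lambda=\Lambda_n\to\infty$. We suppose $\Lambda_n$ so large
that the results of section \ref{sec:two} hold on the
$\Lambda_n^{-1/4}$-neighbourhood of $Q_n$, and that the sides of $Q_n$ are longer
than $n\Lambda_n^{-1/2}$. Choose $(\omega,E)$ uniformly in
$Q_n\times[\Lambda,2\Lambda]$. For $\sigma=(\tau,h,q)\in\Q\times\Q^d\times\Q$,
consider the shifted point
\[
\big(t+\tau/\Lambda,\ \delta+h/\sqrt\Lambda,\ \delta',\ E+q\big).
\]
The total variation distance between its law and that of $(\omega,E)$ tends to zero.

At each shifted point, relabel the eigenvalues up to $4\Lambda$ in order of
increasing $|\lambda_k|$. Give unused labels $\lambda_k=\infty$ and zero
coefficients. Record the countably many numbers
\[
t,\quad E/\Lambda,\quad\lambda_k,\quad a(\Phi_k),\quad b(\Phi_k),\quad A_{jk},\quad
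T_L=\sum_{|\lambda_k|\geq L}\frac{1+\ell_k^2}{1+\lambda_k^2}\quad(L=0,1,\dots),
\]
each in a one-point compactification. Along a subsequence the records for all
$\sigma$ converge jointly in law. By Skorokhod's coupling \cite{Kal} we may assume
that they converge almost surely. The limiting law is \emph{stationary}, that is,
invariant under translations of $\sigma$. The limits of $t$ and of $E/\Lambda$ do
not depend on $\sigma$, and we call the latter $\varrho$.

Lemma \ref{lem:weyl} gives $\E T_L\ll(1+L)^{-1}$. So in the limit, almost surely and
for every $\sigma$,
\begin{equation}\label{eq:tight}
T_0<\infty,\qquad T_L\to0\quad\text{as }L\to\infty .
\end{equation}
Discard the labels with $\lambda_k=\infty$. On the real $\ell^2$ space of the
remaining labels, with basis $e_k$, the limiting records define the following:
\begin{itemize}
\item an operator $H=\operatorname{diag}(\lambda_k)$ with compact resolvent;
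\item a symmetric operator $A$ with $\|A\|\leq4$;
\item linear maps $a,b:\operatorname{Dom}H\to\C^r$, bounded in the graph norm.
\end{itemize}
We call $(H,A,a,b)$ the \emph{model at $\sigma$}. When $\sigma$ is not mentioned it
is $0$. Lemma \ref{lem:comm} becomes
\begin{equation}\label{eq:comm}
\langle Hu,Aw\rangle-\langle Au,Hw\rangle=b(u)\cdot a(w)-a(u)\cdot b(w),
\qquad u,w\in\operatorname{Dom}H .
\end{equation}

\begin{proposition}\label{prop:flow}
Almost surely, for all rational $\tau$ and $q$, the model at $(\tau,0,q)$ is
orthogonally equivalent to $(H+\tau A-q,A,a,b)$.
\end{proposition}
\begin{proof}
Fix an outcome; constants may depend on it, and on $\tau$, $q$ and the label below.
Put $t'=t+\tau/\Lambda$. Let $v$ be the eigenfunction of $H_{t'}$ with a fixed
label, and suppose that its eigenvalue is $E_v=E+q+\mu$ with $\mu$ convergent. Write
$v=\sum_{E_k\leq4\Lambda}w_k\Phi_k+v^\perp$ in the eigenbasis of $H_t$. Test the
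eigenvalue equation against $v^\perp$ and use \eqref{eq:stretch}. This gives
\[
\tfrac14\|H_t^{1/2}v^\perp\|^2\leq|(H_{t'}-H_t)(v,v^\perp)|
\ll\Lambda^{-1/2}\|H_t^{1/2}v^\perp\|,
\]
so $\|H_t^{1/2}v^\perp\|\ll\Lambda^{-1/2}$ and $\|v^\perp\|\ll\Lambda^{-1}$. Testing
against the span of the $\Phi_k$ now gives
\[
\big\|(\operatorname{diag}(\lambda_k)+\tau A-q-\mu)w\big\|\ll\Lambda^{-1},
\qquad\text{and so}\qquad \sum_k(1+\lambda_k^2)w_k^2\ll1 .
\]
By \eqref{eq:tight}, along a subsequence $w$ converges in $\ell^2$, for every such
label, to an eigenvector of the limiting operator $H+\tau A-q$. These eigenvectors
are orthonormal. By \eqref{eq:stretch}, the matrix of $A$ between them is the limit
of the matrix $A$ at the shifted point.

They are also complete. For a fixed label $k$ with $\lambda_k$ finite in the limit,
sum over all eigenfunctions $v$ of $H_{t'}$ to get
\[
\sum_v\frac\Lambda{E_v}(E_v-E_k)^2\langle\Phi_k,v\rangle^2
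=\Lambda\sum_v\frac{|(H_{t'}-H_t)(\Phi_k,v)|^2}{E_v}\ll1 .
\]
So the $v$ with $|E_v-E_k|>L$ carry only $O(L^{-2})$ of the mass of $\Phi_k$.

It remains to identify $a$ and $b$. On the double cover at $p$, let
$g_t=\Lambda\chi(|z|)\rme^{-\rmi\arg z/2}$, where $\chi\geq0$ is a bump function
supported in $(\frac14,\frac12)$. The Bessel expansion shows that an eigenfunction
$u$ of $H_t$ with eigenvalue $E_u\leq5\Lambda$ satisfies
$\int ug_t=m(E_u/\Lambda)a_p(u)$, for a fixed continuous positive function $m$ on
$[0,5]$. Also $\|g_t\|\ll\Lambda^{1/2}$ and $\|g_{t'}-g_t\|\ll\Lambda^{-1/2}$. Hence
\[
m(E_v/\Lambda)\,a_p(v)=\sum_kw_k\,m(E_k/\Lambda)\,a_p(\Phi_k)+O(\Lambda^{-1/2}).
\]
The terms with $|\lambda_k|\geq L$ contribute $O(T_L^{1/2})$, and in the others
$E_k/\Lambda\to\varrho$. So $a_p(v)$ converges to the value of $a_p$ on the limit of
$w$. The same argument with $\rme^{-3\rmi\arg z/2}$ deals with $b$.
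\end{proof}

By Rellich's theorem \cite[theorem VII.3.9]{Ka}, the operator $H+\tau A$ has an
orthonormal basis of real eigenvectors $w_m(\tau)$, with eigenvalues $\mu_m(\tau)$,
all analytic in $\tau\in\R$. We call the functions $\mu_m$ \emph{branches}. They
satisfy $\mu_m'=\langle Aw_m,w_m\rangle\in[-4,4]$. The $w_m$ are analytic in the
graph norm too, since $Hw_m=(\mu_m-\tau A)w_m$.

\section{Levels of constant velocity}

We first show that a linear relation between eigenvalues can be differentiated with
respect to the position of a singular point. We have no regularity in this variable
in the limit, and use recurrence in its place.

\begin{proposition}\label{prop:rigid}
Almost surely the following holds for all rational $\tau_i,c_i$ $(i=1,2,3)$. If
$u_i$ is a unit eigenvector of $H+\tau_iA$ with eigenvalue $\gamma_i$, and
$\sum_ic_i\gamma_i=0$, then $\sum_ic_i\,a_p(u_i)^2=0$ for every $p$.
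\end{proposition}
\begin{proof}
Fix the $\tau_i$ and $c_i$, and a coordinate $\delta_l$ that moves $p$ in the
direction $\zeta$. It is enough to prove that
$\Re\big(\zeta\sum c_ia_p(u_i)^2\big)=0$. Indeed, at a tip $\zeta a_p^2$ is real,
and at a cone point two perpendicular directions are available. By proposition
\ref{prop:flow} we may regard $u_i$ as an eigenvector in the model at
$(\tau_i,0,0)$.

Suppose that the assertion fails with positive probability. Then there are an
integer $K$, and intervals $I_i\subset[-K,K]$ of length $1/2K$, for which the
following event has probability $\alpha>0$. In each of the three models $T_0\leq K$,
and there is a unit eigenvector $u_i$ whose eigenvalue $\gamma_i\in I_i$ is at
distance at least $1/K$ from the rest of the spectrum, such that
\begin{equation}\label{eq:bad}
\sum_ic_i\gamma_i=0,\qquad
\Big|\Re\Big(\zeta\sum_ic_i\,a_p(u_i)^2\Big)\Big|\geq\frac1K .
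\end{equation}
Constants may now depend on $K$ and the $c_i$. Let $\eta>0$ be a small rational and
$m$ a large integer. Translate the event in the coordinate $\delta_l$ by
$h=\eta/m,2\eta/m,\dots,\eta$. By stationarity, with positive probability at least
$\alpha m$ of the translates occur. Fix such an outcome, and write $u_{i,h}$ and
$\gamma_{i,h}$ for the corresponding eigenvectors and eigenvalues.

Each $u_{i,h}$ is a combination of $O(1)$ basis vectors. Let $u^n_{i,h}$ be the same
combination of the eigenfunctions at stage $n$. For fixed $i$ and $n$ these live on
surfaces that differ only in the position of $p$ on a segment, so they lie in one
$L^2$ space. Lemma \ref{lem:move} gives, as $n\to\infty$,
\begin{multline}\label{eq:two}
(\gamma_{i,h'}-\gamma_{i,h})\langle u^n_{i,h},u^n_{i,h'}\rangle
=c_*(h'-h)\Re\big(\zeta\,a_p(u_{i,h})a_p(u_{i,h'})\big)\\
+O(|h'-h|^2)+o(1),
\end{multline}
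where $c_*=\pi c_0\rme^{\pm t/2}$ does not depend on $i$.

Fix one of the translates, $h_0$. Let $\mathcal V^n_i$ be the span of the
eigenfunctions at the shift $(\tau_i,h_0,0)$ whose $\lambda_k$ converge to
$\gamma_{i,h_0}$. Its dimension is $O(1)$. For large $n$, every other eigenfunction
there with $E_k\leq4\Lambda$ has $|\lambda_k-\gamma_{i,h}|\gg1+|\lambda_k|$. By
\eqref{eq:move}, its inner product with $u^n_{i,h}$ is
$O\big(\eta\ell_k/(1+|\lambda_k|)\big)$. Summing the squares, and using the last
part of lemma \ref{lem:move}, we find
\[
\operatorname{dist}(u^n_{i,h},\mathcal V^n_i)=O(\eta)+o(1).
\]

Pass to a subsequence along which the coordinates of the projections of the
$u^n_{i,h}$ onto $\mathcal V_i^n$ converge. These coordinates and the numbers
$a_p(u_{i,h})$ lie in a bounded subset of a space of dimension $O(1)$. So if $m$ is
large in terms of $K$, $\eta$ and $\alpha$, there are $h\neq h'$ such that, for all
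three values of $i$,
\[
\langle u^n_{i,h},u^n_{i,h'}\rangle=1+O(\eta)+o(1),\qquad
|a_p(u_{i,h})-a_p(u_{i,h'})|\leq\eta .
\]
Letting $n\to\infty$ in \eqref{eq:two} gives
\[
\frac{\gamma_{i,h'}-\gamma_{i,h}}{h'-h}=c_*\Re\big(\zeta\,a_p(u_{i,h})^2\big)+O(\eta).
\]
Multiply by $c_i$ and sum. The left-hand side vanishes, which contradicts
\eqref{eq:bad} when $\eta$ is small.
\end{proof}

\begin{proposition}\label{prop:affine}
Almost surely, whenever $\mu_m$ is an affine function of $\tau$, the vector $w_m(0)$
is an eigenvector of $A$.
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the set of distinct affine functions among the branches. For
$\mu\in\mathcal A$ choose $m$ with $\mu_m=\mu$, and put
\[
s_\mu(\tau)=\big(a_p(w_m(\tau))^2\big)_p,\qquad
W_\mu(\tau)=\sum_{k:\,\mu_k=\mu}a(w_k(\tau))\cdot b(w_k(\tau)).
\]
Proposition \ref{prop:rigid} with coefficients $(1,-1,0)$ shows that $s_\mu$ does
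not depend on the choice of unit eigenvector. With coefficients $(1,-2,1)$ and
equally spaced $\tau_i$, it shows that $s_\mu$ is affine in $\tau$. The function
$W_\mu$ is a trace over $\ker(H+\tau A-\mu(\tau))$ for all $\tau$ outside a discrete
set. So $s_\mu$ and $W_\mu$ depend only on the equivalence class of the model.

Let $\psi\geq0$ be a bounded continuous function, and write
$\psi_\mu(\tau)=\psi(s_\mu(\tau),W_\mu(\tau))$. We claim that, for rational $\tau$,
\begin{equation}\label{eq:transport}
\E\sum_{\mu\in\mathcal A,\ 0\leq\mu(0)<1}\psi_\mu(\tau)
=\E\sum_{\mu\in\mathcal A,\ 0\leq\mu(0)<1}\psi_\mu(0).
\end{equation}
The measure $\E\sum_\mu\psi_\mu(\tau)\delta_{(\mu(0),\mu')}$ on $\R\times[-4,4]$ is
locally finite, because $\E T_0<\infty$. By proposition \ref{prop:flow} and
stationarity in $q$, it is invariant under rational translations of the first
coordinate. It is therefore the product of Lebesgue measure with a finite measure,
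and is preserved by the shear $(\lambda,v)\mapsto(\lambda+\tau v,v)$. So on the left
of \eqref{eq:transport} we may replace the condition on $\mu(0)$ by the same
condition on $\mu(\tau)$. Stationarity in $\tau$ then proves the claim.

Take $\psi=(1+|s|)^{-1}$ and let $\tau\to\infty$. The terms on the left with
non-constant $s_\mu$ tend to zero, and the others do not change. So almost surely
every $s_\mu$ with $0\leq\mu(0)<1$ is constant, and by stationarity in $q$ every
$s_\mu$ is. By continuity, $a(w_m(\tau))$ is constant on every affine branch.

Now let $w=w_m(\tau)$ belong to an affine branch $\mu$ of slope $v$, and write
$\dot w$ for its derivative. Then
\[
(H+\tau A-\mu)w=0,\qquad (H+\tau A-\mu)\dot w=-(A-v)w .
\]
The left-hand side of \eqref{eq:comm} is unchanged when $H$ and $A$ are replaced by
$H+\tau A-\mu$ and $A-v$. Taking $u=\dot w$ in it, and using $a(\dot w)=0$, we obtain
\begin{equation}\label{eq:virial}
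\frac{\rmd}{\rmd\tau}\big(a(w)\cdot b(w)\big)=-\|(A-v)w\|^2 .
\end{equation}
Thus $W_\mu$ is non-increasing. By \eqref{eq:transport} with
$\psi=\frac\pi2+\arctan W$, and stationarity in $q$, almost surely
$W_\mu(1)=W_\mu(0)$ for all $\mu\in\mathcal A$. So the right-hand side of
\eqref{eq:virial} vanishes for $0\leq\tau\leq1$.
\end{proof}

\begin{proposition}\label{prop:null}
Let $F\subset[-1,1]$ be compact and of measure zero. Almost surely, every label $j$
of the model with $A_{jj}/\varrho\in F$ has $A_{jk}=0$ for all $k\neq j$.
\end{proposition}
\begin{proof}
Let $Z_L$ be the set of $\tau\in[0,1]$ at which either two non-identical branches
meet at a value in $[-L,L]$, or a non-affine branch has $|\mu_m|\leq L$ and
$\mu_m'/\varrho\in F$. Only finitely many branches enter $[-L,L]$ for
$\tau\in[0,1]$. By analyticity, $Z_L$ is compact and of measure zero. Hence the
proportion of the points $0,1/k,\dots,1$ that lie in $Z_L$ tends to zero as
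$k\to\infty$. By proposition \ref{prop:flow} and stationarity, each of these points
lies in $Z_L$ with the same probability. So almost surely $0\notin Z_L$ for every
$L$.

It follows that $\ker(H-\lambda_j)$ is spanned by vectors $w_m(0)$ with a common
branch $\mu$. The compression of $A$ to this space is the scalar $\mu'(0)$, so
$A_{jj}=\mu'(0)$. If $A_{jj}/\varrho\in F$ then $\mu$ is affine, and proposition
\ref{prop:affine} gives $Ae_j=A_{jj}e_j$.
\end{proof}

\section{Application to billiards and translation surfaces}

We now return to finite energies.

\begin{proposition}\label{prop:uniform}
Let $F\subset[-1,1]$ be compact and of measure zero, and let $\alpha>0$. There is an
$\epsilon>0$, depending only on $F$, $\alpha$ and $r$, such that for every standard
family with $r$ singular points and every box $Q$,
\[
\limsup_{\Lambda\to\infty}\frac1{|Q|}\int_Q
\Lambda^{-1}\#\{j\in\J:\kappa_j\in F_\epsilon\}\,\rmd\omega\leq\alpha .
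\]
\end{proposition}
\begin{proof}
Suppose not. Then for each $n$ there are a family and a box $Q_n$ for which the
average with $\epsilon=1/n$ exceeds $\alpha$ for arbitrarily large $\Lambda$. We may
take the families to be all of one kind.

We have $|F_\epsilon|\to0$ as $\epsilon\to0$. So lemmas \ref{lem:sharp} and
\ref{lem:tail} provide $\eta>0$ and $L\geq1$, independent of $n$, with the following
property. Call $j\in\J$ \emph{marked} if
\[
\kappa_j\in F_{1/n},\qquad\sum_{k\neq j,\ |E_k-E_j|\leq L}A_{jk}^2\geq\eta .
\]
Then, for each large $n$, there are arbitrarily large $\Lambda$ for which the average
number of marked levels is at least $\alpha\Lambda/2$. (Lemma \ref{lem:sharp} can be
averaged over $Q_n$ because $\#\J\ll\Lambda$.) Choose such a $\Lambda_n$, large
enough for section \ref{sec:limit} and for the bound $\E(n_0D)\ll1$ of lemma
\ref{lem:cluster}.

Let $Y_n$ be the number of marked levels with $|\lambda_j|\leq1$. Then
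\[
\E Y_n\geq\frac\alpha2,\qquad
\E Y_n^2\leq\E(n_0Y_n)\leq\frac{L+2}\eta\,\E(n_0D)\ll\frac L\eta .
\]
By the Cauchy--Schwarz inequality, the probability that $Y_n\geq1$ is bounded away
from zero. Pass to the local limit. With positive probability, $Y_n\geq1$ for
infinitely many $n$. By \eqref{eq:tight}, the labels with $|\lambda_k|\leq L+1$ stay
bounded, so a single label $j$ is marked, with $|\lambda_j|\leq1$, infinitely often.
In the limit it has $A_{jj}/\varrho\in F$ and $\sum_{k\neq j}A_{jk}^2\geq\eta$. This
contradicts proposition \ref{prop:null}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The limits $\nu^\omega$ exist by weak-$*$ compactness in $L^\infty(\Omega)$, applied
to a countable dense set of continuous test functions. Sum proposition
\ref{prop:uniform} over dyadic ranges of energy and use Weyl's law. Since
$F_\epsilon$ is open, \eqref{eq:young} gives
\[
\frac1{|Q|}\int_Q\nu^\omega(F_\epsilon)\,\rmd\omega\leq4\pi\alpha
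\qquad\text{for every box }Q .
\]
By Lebesgue's differentiation theorem, for almost every $\omega$ the measure
$\nu^\omega$ is the weak limit of its averages over cubes shrinking to $\omega$. For
such $\omega$ we have $\nu^\omega(F_\epsilon)\leq4\pi\alpha$ for all $F$ and
$\alpha$ simultaneously, with $\epsilon=\epsilon(F,\alpha,r)$. So $\nu^\omega$
vanishes on compact null sets, and is absolutely continuous.

Now take $4\pi\alpha=\frac12$ and let $F$ run over single points. Finitely many of
the intervals $F_\epsilon$ cover $[-1,1]$. So there is an $\epsilon_r>0$ such that
every interval of length $2\epsilon_r$ has mass at most $\frac12$. The variance is
then at least $c_r=\epsilon_r^2/2$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:main}]
It is enough to treat almost every member of a standard family. For billiards we let
$\delta'$ list the transverse positions of the barriers. For surfaces we let
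$\delta'$ run over a chart in the space of surfaces of area one, and apply Fubini's
theorem. The numbers $\kappa_j$ are unchanged by dilations.

Take a limit \eqref{eq:young} on a box of parameters. By Mazur's lemma, there are
convex combinations of the $\nu^\omega_{\Lambda_n}$, with $n\geq k$ in the $k$-th
combination, that converge weakly to $\nu^\omega$ for almost every $\omega$. Since
$\int\kappa^2\,\rmd\nu^\omega\geq c_r$, this proves (iii).

Let a set of indices have lower density $\alpha>0$, and let $F$ be the compact set
of limit points of $\kappa_j$ along it. Then
$\liminf_\Lambda\nu^\omega_\Lambda(F_\epsilon)\geq\alpha$ for every $\epsilon>0$.
Hence $\nu^\omega(\overline{F_\epsilon})\geq\alpha$, and so
$\nu^\omega(F)\geq\alpha$. As $\nu^\omega$ is absolutely continuous, $|F|>0$. This
proves (i).

By \cite[theorem 1 and remark 3]{MR}, for any orthonormal eigenbasis on a
translation surface, $|\Phi_j|^2$ converges weakly to area measure along a set of
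indices of density one. The same holds for a barrier billiard, whose eigenfunctions
lift to a positive proportion of an eigenbasis on the unfolded surface. Intersect
the given set of indices with this one. Every limit point $v$ of $\kappa_j$ along
the intersection is attained on a subsequence that has a quantum limit
$\mathfrak m$ on $S^*M^\circ$. This projects to area measure, and in particular has
mass one. So none of the unit mass of $|\nabla\Phi_j|^2/E_j$ escapes from $M^\circ$,
and $v=\int\cos2\theta\,\rmd\mathfrak m$. Part (ii) now follows from (i).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bh} R.~Bhatia, \emph{Matrix Analysis}, Springer, 1997.
\bibitem{Bo} E.~Bogomolny, Barrier billiard and random matrices, \emph{J. Phys. A} 55 (2022).
\bibitem{BS} E.~Bogomolny and C.~Schmit, Structure of wave functions of pseudointegrable billiards, \emph{Phys. Rev. Lett.} 92 (2004) 244102.
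\bibitem{FU} O.~Friedland and H.~Uebersch\"ar, Scarred quasimodes on translation surfaces, arXiv:1812.08467.
\bibitem{Go} S.~Gomes, Percival's conjecture for the Bunimovich mushroom billiard, \emph{Nonlinearity} 31 (2018).
\bibitem{GH} S.~Gomes and A.~Hassell, Semiclassical scarring on tori in KAM Hamiltonian systems, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Gr} P.~Grisvard, \emph{Singularities in Boundary Value Problems}, Masson, 1992.
\bibitem{Gu} C.~E.~Guti\'errez, \emph{The Monge--Amp\`ere Equation}, Birkh\"auser, 2001.
\bibitem{Ha} A.~Hassell, Ergodic billiards that are not quantum unique ergodic, \emph{Ann. of Math.} 171 (2010).
\bibitem{Kal} O.~Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.
\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
\bibitem{KMW} J.~P.~Keating, J.~Marklof and B.~Winn, Localised eigenfunctions in \v{S}eba billiards, arXiv:0909.3797.
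\bibitem{KK} A.~Kokotov and D.~Korotkin, Tau-functions on spaces of Abelian differentials and higher genus generalizations of Ray--Singer formula, \emph{J. Differential Geom.} 82 (2009).
\bibitem{KU} P.~Kurlberg and H.~Uebersch\"ar, Superscars in the \v{S}eba billiard, \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{LZ} Z.~Li and M.~Zworski, Bouncing-ball modes in ergodic billiards, arXiv:2609.36501.
\bibitem{MR} J.~Marklof and Z.~Rudnick, Almost all eigenfunctions of a rational polygon are uniformly distributed, \emph{J. Spectr. Theory} 2 (2012) 107--113.
\bibitem{MoR} L.~Morin and G.~Rivi\`ere, Quantum unique ergodicity for magnetic Laplacians on $\mathbb T^2$, arXiv:2411.18449.
\bibitem{Pe} P.~Pechukas, Distribution of energy eigenvalues in the irregular spectrum, \emph{Phys. Rev. Lett.} 51 (1983).
\bibitem{RB} P.~J.~Richens and M.~V.~Berry, Pseudointegrable systems in classical and quantum mechanics, \emph{Physica D} 2 (1981).
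\bibitem{Se} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).
\bibitem{Yu} T.~Yukawa, New approach to the statistical properties of energy levels, \emph{Phys. Rev. Lett.} 54 (1985).
\bibitem{ZZ} S.~Zelditch and M.~Zworski, Ergodicity of eigenfunctions for ergodic billiards, \emph{Comm. Math. Phys.} 175 (1996).
\end{thebibliography}
\end{document}
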